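\documentclass[12pt]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\rat}{\dashrightarrow}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\kb}{\bar k}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}

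\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{Finiteness of Fourier--Mukai partners up to flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the Fourier--Mukai partners of a smooth projective
  threefold which is not Calabi--Yau form finitely many classes under
  flops.  In any dimension \(n\), the partners form finitely many
  \(K\)-equivalence classes if \(K_X\) or \(-K_X\) has Iitaka
  dimension at least \(n-2\), if \(X\) has maximal Albanese dimension,
  or if \(X\) is hyperk\"ahler, of any deformation type.
\end{abstract}

\maketitle

\section{Introduction}

Let \(X\) be a smooth projective complex variety and \(D(X)\) its
bounded derived category of coherent sheaves.  Write \(\FM(X)\) for
the set of isomorphism classes of its Fourier--Mukai partners, the
smooth projective varieties \(Y\) with \(D(Y) \cong D(X)\).  Kawamata
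conjectured that this set is always finite~\cite[Conjecture
1.5]{kawamataequiv}.  That is true for
surfaces~\cite{bmsurfaces},\cite{kawamataequiv}, but Lesieutre showed
that it fails for the blow-up of \(\P^3\) at \(8\) very general
points~\cite{lesieutre}.  His partners are all connected by flops.  In
particular they are \emph{\(K\)-equivalent}: they are birational, and
their canonical divisors agree on a common resolution.  Partners need
not be birational in general~\cite{uehara}, and so the example leaves
open whether flops are the only source of infinite families.

\begin{question*}
  Does \(\FM(X)\) always consist of finitely many \(K\)-equivalence
  classes?
\end{question*}

We prove that it does for all threefolds other than Calabi--Yau
threefolds, and for large classes of varieties in every dimension.
Here a threefold is \emph{Calabi--Yau} if \(K_X \equiv 0\) and
\(H^1(X,\cO_X) = 0\).  A \emph{\(K\)-trivial fibration} of \(X\) is a
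smooth proper morphism \(X^0 \to B\), defined on a dense open subset
of \(X\), whose fibers are connected and have numerically trivial
canonical class.  The base is allowed to be a point.

\begin{theorem*}
  Let \(X\) be a smooth projective variety of dimension \(n\)
  satisfying one of the following conditions.
  \begin{itemize}
  \item[(a)] \(X\) is a threefold and is not Calabi--Yau.
  \item[(b)] The fibers of every \(K\)-trivial fibration of \(X\) have
    dimension at most \(2\) or are abelian varieties.  This holds if
    \(\kappa(X,K_X) \geq n-2\), if \(\kappa(X,-K_X) \geq n-2\), or if
    \(X\) has maximal Albanese dimension.
  \item[(c)] \(X\) is hyperk\"ahler, that is, irreducible holomorphic
    symplectic.
  \end{itemize}
  Then \(\FM(X)\) consists of finitely many \(K\)-equivalence classes.
\end{theorem*}

Smooth projective threefolds that are \(K\)-equivalent are connected
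by flops and are derived-equivalent~\cite{bridgeland},\cite[\S
4]{kawamataequiv}.  In case (a), therefore, \(\FM(X)\) is exactly the
set of smooth projective threefolds obtained by flops from a finite
list.  When the number of minimal models is known to be finite, we
obtain the conjecture in its original form.

\begin{corollary*}
  The set \(\FM(X)\) is finite if \(X\) is a threefold with \(K_X\)
  nef which is not Calabi--Yau, if \(K_X\) is semiample and
  \(\kappa(X) \geq n-2\), or if \(X\) is hyperk\"ahler with \(b_2(X)
  \geq 5\).
\end{corollary*}

\noindent The proof has three parts, carried out in Sections 2, 3, and 4.
\begin{enumerate}
\item Every \(X\) has a single \(K\)-trivial fibration \(X \rat B\)
  which is shared by all of its partners.  The generic fibers are
  derived-equivalent over \(\C(B)\), and they determine the partners
  up to \(K\)-equivalence.
\item Over \(\C(B)\), a torsor under an abelian variety, or a surface
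  with torsion canonical class, has only finitely many partners.
\item Irregular threefolds with \(K_X \equiv 0\) and hyperk\"ahler
  manifolds can be treated by Hodge theory.  In the second case the
  partners are controlled by the cusps of an arithmetic group.
\end{enumerate}

The set \(\FM(X)\) is always countable~\cite{toen}, and it is finite
for abelian varieties~\cite{orlovabelian} and toric
varieties~\cite{kawamatatoric}.  If \(K_X\) or \(-K_X\) is big, it is
a single \(K\)-equivalence class~\cite{kawamataequiv}.  The closest
precedent for (1) is the work of Toda~\cite{toda}, who showed that
equivalences are compatible with pluricanonical divisors, and so
described the partners of threefolds of positive Kodaira dimension in
terms of flops and relative moduli spaces.  We use Campana's quotient
in place of the Iitaka fibration, and so need no positivity of \(\pm
K_X\).  In (2), curves of genus one were treated by Antieau, Krashen,
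and Ward~\cite{akw} and K3 surfaces by Takamatsu~\cite{takamatsu}.  In
(3), Beckmann proved that a manifold of \(K3^{[n]}\)-type has finitely
many partners of the same type~\cite{beckmann}.  Our argument rests on
a theorem of Taelman~\cite{taelman}, and the idea of counting partners
by cusps goes back to Ma's work on K3 surfaces~\cite{ma}.

We do not answer the question for Calabi--Yau threefolds.  The remarks
at the end explain how that case is tied to the open problem of
whether these threefolds form a bounded family.

\section{The fibration}

Write \(p_1\) and \(p_2\) for the projections from a product.  If
\(X\) and \(Y\) are smooth and projective, call a closed subset \(R
\subset X \times Y\) \emph{crepant} if \(p_1^*K_X \cdot C = p_2^*K_Y
\cdot C\) for every curve \(C \subset R\).  Finite unions and
transposes of crepant subsets are crepant.  So is a composite \(R_2
\circ R_1\), since every curve in it is dominated by a curve in \(R_1
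\times_Y R_2\).  Recall that by a theorem of Orlov, valid over any
field, a linear exact equivalence \(D(X) \to D(Y)\) has a kernel \(\cE
\in D(X \times Y)\), unique up to isomorphism~\cite[Theorem
5.14]{huybrechts}.

\begin{lemma}
\label{crepant}
The support of the kernel of an equivalence is crepant, and both of
its projections are surjective with connected fibers.  A birational
map whose graph is contained in a crepant subset is a
\(K\)-equivalence.
\end{lemma}
\begin{proof}
  The first sentence is~\cite[Lemmas 6.4, 6.7, 6.11]{huybrechts}.  For
  the second, let \(V\) be a resolution of the graph of \(Y_1 \rat
  Y_2\).  The divisor \(\Delta = K_{V/Y_1} - K_{V/Y_2}\) is
  numerically trivial, and its pushforward to \(Y_2\) is effective.
  By the negativity lemma \(\Delta \geq 0\), and by symmetry \(\Delta
  = 0\).
\end{proof}

In what follows, to \emph{shrink} \(B\) is to replace it by a dense
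open subset, and every variety over \(B\) by the corresponding
preimage.

\begin{lemma}
\label{fibration}
There are a \(K\)-trivial fibration \(f : X^0 \to B\) of \(X\) and a
crepant subset \(W \subset X \times X\) containing \(X^0 \times_B
X^0\), with the following property.  Let \(Z \subset X \times Y\) be
the support of the kernel of any equivalence \(D(X) \to D(Y)\).  After
shrinking \(B\), there are a dense open subset \(Y^0 \subset Y\) and a
smooth proper morphism \(g : Y^0 \to B\) with connected fibers, such
that
\[
Z \cap (X^0 \times Y) = Z \cap (X \times Y^0) \subset X^0 \times_B Y^0 .
\]
\end{lemma}
\begin{proof}
  Let \(\Sigma\) be a finite set of equivalences from \(D(X)\) to the
  derived categories of various partners, including the identity.  The
  support \(Z \subset X \times Y\) of each kernel gives a proper
  family of connected closed subsets \(Z_y \subset X\), for \(y \in
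  Y\).  Call two points of \(X\) \(\Sigma\)-equivalent if they are
  joined by a chain of such subsets.  The quotient theorem of Campana
  and Koll\'ar~\cite{campana},\cite[IV.4.16]{kollar} gives a dense
  open subset \(X^0 \subset X\) and a proper morphism \(f : X^0 \to
  B\) whose fibers are \(\Sigma\)-equivalence classes.  After
  shrinking, \(B\) and \(f\) are smooth, and so the fibers are
  irreducible.  Choose \(\Sigma\) so that their dimension is as large
  as possible.

  Let \(R \subset X \times X\) be the union of the composites \(Z^t
  \circ Z\) over \(\Sigma\).  The irreducible variety \(X^0 \times_B
  X^0\) is covered by the countably many closed sets \(R, R \circ R,
  \dots\), and hence lies in one of them, say \(W\).  By
  Lemma~\ref{crepant}, \(W\) is crepant.  If \(C\) is a curve in a
  fiber of \(f\) and \(x \in C\), then \(\{x\} \times C \subset W\),
  and so \(K_X \cdot C = 0\).  Thus \(f\) is a \(K\)-trivial
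  fibration.

  Now take any equivalence \(D(X) \to D(Y)\), with support \(Z\), and
  add it to \(\Sigma\).  The new class of a general point is
  irreducible and contains the old one.  By the choice of \(\Sigma\)
  the two are equal.  After shrinking \(B\), then, every \(Z_y\) that
  meets \(X^0\) lies in a single fiber of \(f\).  The set \(Y^0\) of
  such \(y\) is the complement of \(p_2(Z \setminus (X^0 \times Y))\),
  and so is open.  We have \(Z \cap (X^0 \times Y) = Z \cap (X \times
  Y^0)\); call this set \(Z^0\).

  The image of \(Z^0\) in \(Y^0 \times B\) is closed, and its
  projection to the smooth variety \(Y^0\) is proper and bijective.
  It is therefore the graph of a morphism \(g : Y^0 \to B\).  The map
  \(Z^0 \to X^0 \to B\) is proper with connected fibers, and \(Z^0 \to
  Y^0\) is surjective, so \(g\) is proper with connected fibers too.
  It is smooth after shrinking \(B\) once more.
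\end{proof}

Fix \(f\), and put \(k = \C(B)\).  For each partner \(Y\) choose one
equivalence, and write \(X_k\) and \(Y_k\) for the generic fibers of
\(f\) and \(g\).  These are smooth, projective, and geometrically
connected over \(k\).

\begin{lemma}
\label{generic}
For every partner \(Y\) there is a \(k\)-linear exact equivalence
\(D(X_k) \cong D(Y_k)\).  If \(Y\) and \(Y'\) are partners and \(Y_k\)
and \(Y'_k\) are birational over \(k\), then \(Y\) and \(Y'\) are
\(K\)-equivalent.
\end{lemma}
\begin{proof}
  Shrink \(B\) so that Lemma~\ref{fibration} applies to \(Y\) and \(B
  = \Spec A\) is affine.  Let \(\cE^0\) be the restriction of the
  kernel to \(X^0 \times Y^0\).  Its support \(Z^0\) is proper over
  both factors.  The kernel of the inverse equivalence is supported on
  \(Z^t\), and the equality in Lemma~\ref{fibration} shows that
  convolution of the two kernels commutes with restriction to \(X^0\)
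  and \(Y^0\).  Thus \(\cE^0\) is an invertible kernel, and defines an
  equivalence \(\Phi^0 : D(X^0) \to D(Y^0)\).

  Convolution with \(\cE^0\) identifies \(\End(\cO_\Delta) =
  H^0(X^0,\cO) = A\) with \(\End(\cE^0)\).  In other words, every
  endomorphism of \(\cE^0\) is multiplication by a function \(p_1^*
  f^* a'\) with \(a' \in A\).  Apply this to multiplication by \(p_2^*
  g^* a\), for \(a \in A\).  The function \(p_1^*f^*a' - p_2^*g^*a\)
  acts as zero on \(\cE^0\), and so vanishes at every point of
  \(Z^0\).  Since \(Z^0\) lies in \(X^0 \times_B Y^0\) and maps onto
  \(B\), we get \(a' = a\).  Hence \(\Phi^0\) is \(A\)-linear.  The
  category \(D(X_k)\) is obtained from \(D(X^0)\) by tensoring the
  groups of morphisms with \(k\) over \(A\), and similarly for \(Y\).
  So \(\Phi^0\) induces the required equivalence.

  For the second statement, let \(Z\) and \(Z'\) be the two supports,
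  and shrink \(B\) to suit both.  Suppose that \(y \in Y^0\) and \(y'
  \in Y'^0\) lie over the same point of \(B\).  Choose \(x \in Z_y\)
  and \(x' \in Z'_{y'}\).  Then \(f(x) = f(x')\), so \((x,x') \in W\),
  and \((y,y')\) belongs to the crepant set \(Z' \circ W \circ Z^t\).
  This closed set therefore contains the graph of any birational map
  \(Y \rat Y'\) over \(B\), and Lemma~\ref{crepant} applies.
\end{proof}

\section{The generic fiber}

In this section \(k\) is the function field of a complex variety,
possibly \(k = \C\).  Its algebraic closure \(\kb\) is abstractly
isomorphic to \(\C\), so results about complex varieties apply over
\(\kb\).  Let \(F\) and \(F'\) be smooth projective geometrically
connected varieties over \(k\).  Write \(F \approx F'\) if there is an
equivalence \(D(F_{\kb}) \to D(F'_{\kb})\) whose kernel is isomorphic
to all of its Galois conjugates; we call such an equivalence
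\emph{invariant}.  This is an equivalence relation, and it holds
whenever \(D(F) \cong D(F')\) over \(k\).  The weaker notion is
convenient because it passes to canonical covers.

\begin{lemma}
\label{torsors}
If \(F_{\kb}\) is an abelian variety, there are only finitely many
\(F' \approx F\), up to isomorphism over \(k\).
\end{lemma}
\begin{proof}
  The variety \(F\) is a torsor under the abelian variety \(A =
  \Aut^0(F)\).  Any \(F' \approx F\) is geometrically
  abelian~\cite[Theorem 0.4]{hnw}, and so is a torsor under some
  \(A'\).  The group \(H = A \times \hat A\) acts on \(D(F_{\kb})\) by
  translations and tensor products.  We use two results of
  Orlov~\cite{orlovabelian}.  First, conjugation by an equivalence
  \(\Phi : D(F_{\kb}) \to D(F'_{\kb})\) gives an isomorphism of
  abelian varieties \(u_\Phi : H_{\kb} \to (A' \times \hat
  A')_{\kb}\).  Second, \(\Phi \mapsto u_\Phi\) gives an exact
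  sequence
  \[
  0 \to \Z \times H(\kb) \to \Aut D(F_{\kb}) \to U \to 1,
  \]
  where \(\Z\) acts by shifts and \(U = \{ u \in \End(H_{\kb}) :
  u^\dagger u = 1\}\), for an anti-involution \(\dagger\) built from
  duality.

  If \(\Phi\) is invariant, then \(u_\Phi\) is defined over \(k\), and
  \(A'\) is isomorphic to a subvariety of \(H\).  An abelian variety
  over any field has only finitely many abelian subvarieties up to
  isomorphism~\cite{loz}.  Replacing \(F\) by one partner for each
  possible \(A'\), we may restrict attention to torsors \(F'\) under
  \(A\) itself.

  Let \(U_k = U \cap \End_k(H)\).  This is an arithmetic group, and so
  is finitely generated~\cite{borel}.  For \(A\)-torsors \(F_1\),
  \(F_2\) and \(u \in U_k\), consider the equivalences \(\Phi :
  D(F_{1,\kb}) \to D(F_{2,\kb})\) with \(u_\Phi = u\), up to shift and
  isomorphism.  They form a torsor under \(H(\kb)\) with a compatible
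  continuous Galois action.  Let \(t(F_1,F_2,u) \in H^1(k,H)\) be its
  class.  Composition of equivalences gives
  \[
  t(F_1,F_3,vu) = t(F_2,F_3,v) + v \cdot t(F_1,F_2,u).
  \]
  An equivalence with \(u_\Phi = 1\) is, up to shift, an isomorphism
  of torsors followed by tensor product with a point of \(\hat A\).
  Thus \(t(F_1,F_2,1) = ([F_2]-[F_1],0)\).

  The function \(\delta(u) = t(F,F,u)\) is a crossed homomorphism on
  \(U_k\).  Its values lie in the \(\End_k(H)\)-submodule of
  \(H^1(k,H)\) generated by its values on a finite set of generators.
  This submodule is finitely generated over \(\Z\) and torsion, and so
  \(\delta\) takes finitely many values.  If \(\Phi : D(F_{\kb}) \to
  D(F'_{\kb})\) is invariant, then
  \[
  0 = t(F,F',u_\Phi) = ([F']-[F],0) + \delta(u_\Phi),
  \]
  which leaves finitely many possibilities for \([F'] \in H^1(k,A)\).
\end{proof}

The next proof uses the finiteness of certain conjugacy classes of
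automorphism groups.  That statement is Lemma~\ref{conjugacy}, which
we defer to the end of the paper.

\begin{lemma}
\label{covers}
Suppose that \(\omega_F\) has finite order, and that the canonical
cover of \(F_{\kb}\) is an abelian variety or a K3 surface.  Then
there are only finitely many \(F' \approx F\), up to isomorphism over
\(k\).
\end{lemma}
\begin{proof}
  Let \(m\) be the order of \(\omega_F\), and let \(\Phi\) be an
  invariant equivalence from \(F\) to \(F'\).  Then \(\omega_{F'}\)
  also has order \(m\)~\cite[Proposition 4.1]{huybrechts}.  Choose
  canonical covers \(\wt F \to F\) and \(\wt F' \to F'\) over \(k\).
  They are \'etale, with group \(\mu_m \subset k^*\).  By~\cite[Lemma
  4.3, Theorem 4.5]{bmquotient}, \(\Phi\) lifts to an equivalence
  \(\wt\Phi\) of the covers over \(\kb\), and any two lifts differ by
  a unique deck transformation of \(\wt F'\).  The Galois conjugates
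  of \(\wt\Phi\) are again lifts, and so they define a character
  \(\Gal(\kb/k) \to \mu_m\).  Twisting \(\wt F'\) by this character
  gives another \(\mu_m\)-cover of \(F'\), for which \(\wt\Phi\) is
  invariant.  We may thus assume that \(\wt F' \approx \wt F\).

  In the abelian case, Lemma~\ref{torsors} leaves finitely many
  choices for \(\wt F'\).  By Lemma~\ref{conjugacy}, each has finitely
  many quotients by groups of order \(m\).

  Suppose instead that \(\wt F\) is a K3 surface
  (cf.~\cite{takamatsu}).  Any \(S \approx \wt F\) is a K3 surface,
  and there are finitely many possibilities for
  \(S_{\kb}\)~\cite[Proposition 5.3]{bmsurfaces}.  Choose a finite
  Galois extension \(L/k\) such that \(\Gal(\kb/L)\) acts trivially on
  \(H^2(\wt F_{\kb},\Z/3(1))\).  The Mukai vector of an invariant
  kernel is integral and Galois-invariant.  It gives an isomorphism
  between the Galois modules \(\Z_3 \oplus H^2(-,\Z_3(1)) \oplus
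  \Z_3\) of \(\wt F_{\kb}\) and \(S_{\kb}\).  Hence \(\Gal(\kb/L)\)
  acts trivially on \(H^2(S_{\kb},\Z/3(1))\), and so on
  \(\NS(S_{\kb})/3\).  An automorphism of finite order of a \(\Z\)- or
  \(\Z_3\)-lattice which is trivial modulo \(3\) is the identity.  It
  follows that \(\Gal(\kb/L)\) acts trivially on \(\NS(S_{\kb})\).

  Let \(S_1, S_2 \approx \wt F\), let \(\phi : S_{1,\kb} \to
  S_{2,\kb}\) be an isomorphism, and let \(\sigma \in \Gal(\kb/L)\).
  The automorphism \(\phi^{-1} \circ \sigma(\phi)\) acts trivially on
  the N\'eron--Severi group, and so has finite order.  It also acts
  trivially on \(H^2\) modulo \(3\), hence on \(H^2\), and so is the
  identity~\cite[Ch.\ 15]{k3book}.  Thus every such \(\phi\) is
  defined over \(L\).  In particular \(\wt F'_L\) is one of finitely
  many surfaces over \(L\), each having all of its geometric
  automorphisms defined over \(L\).  Finally, \(F'\) is the quotient
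  of \(\wt F'_L\) by the finite group \(\mu_m \times \Gal(L/k)\) of
  automorphisms over \(k\), and Lemma~\ref{conjugacy} applies again.
\end{proof}

\section{The remaining cases}

We return to complex varieties.  For \(V\) smooth and projective, let
\(H(V) = \bigoplus_i H^{2i}(V,\Q)(i)\), a polarizable Hodge structure
of weight \(0\).  Let \(\Lambda(V) \subset H(V)\) be the lattice of
Mukai vectors \(\ch(\xi)\sqrt{\td V}\) of classes \(\xi\) in
topological \(K\)-theory.  A derived equivalence induces an
isomorphism \(H(V) \to H(V')\) preserving the Hodge structure, the
lattice, and the Mukai pairing~\cite[\S 5.2]{huybrechts},\cite[\S
2]{addingtonthomas}.

\begin{lemma}
\label{irregular}
If \(X\) is a threefold with \(K_X \equiv 0\) and \(H^1(X,\cO_X) \neq
0\), then \(\FM(X)\) is finite.
\end{lemma}
\begin{proof}
  The bundle \(\omega_X\) has finite order \(m\)~\cite{beauville}.
  For a partner \(Y\), the canonical covers \(\wt X\) and \(\wt Y\)
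  have degree \(m\) and are derived-equivalent.  By
  Lemma~\ref{covers}, we may assume that they are not abelian.  They
  have trivial canonical bundle, and \(h^{0,1}(\wt Y) = h^{0,1}(\wt X)
  > 0\) by~\cite{popaschnell}.

  Recall the structure of such a variety (cf.~\cite{beauville}).  The
  group \(E = \Aut^0(\wt Y)\) is an abelian variety, and its action
  induces an isogeny \(E \to \Alb(\wt Y)\).  If \(G\) is the kernel of
  this isogeny and \(S\) is a fiber of the Albanese map, then \(\wt Y
  = (E \times S)/G\).  The fiber \(S\) is connected, with trivial
  canonical bundle.  The abelian group \(G\) acts faithfully on \(S\),
  preserving its volume form, and \(H^1(S,\Q)^G = 0\).  The last two
  conditions rule out \(\dim S = 1\).  So \(E\) is an elliptic curve,
  and \(S\) is a K3 or abelian surface.  We show that there are
  finitely many possibilities for \(|G|\), for \(E\), and for \(S\).

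  If \(S\) is a K3 surface, then \(|G| \leq 16\)~\cite{nikulin}.  If
  \(S\) is abelian, the image of \(G\) in \(\Aut H_1(S,\Z)\) has
  bounded order, and some \(g \in G\) has nontrivial linear part.
  That linear part has finite order and determinant \(1\) on \(\C^2\),
  so \(1\) is not an eigenvalue, and \(g\) has between \(1\) and
  \(16\) fixed points.  The translations in \(G\) act freely on these
  points.  Hence \(|G|\) is bounded in both cases.

  The group \(\Aut^0 \times \Pic^0\) is a derived
  invariant~\cite{rouquier}.  So \(E\) is a subvariety of a fixed
  abelian variety, and there are finitely many choices for
  it~\cite{loz}.

  Let \(\Theta(V)\) be the intersection of \(\Lambda(V)\) with the
  unique sub-Hodge structure of \(H(V)\) complementary to the Hodge
  classes.  Then \(\Theta(\wt Y) \cong \Theta(\wt X)\).  Let \(T\) be
  the transcendental lattice of \(S\), on which \(G\) acts trivially,
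  and let \(\pi : E \times S \to \wt Y\) be the quotient map.  Since
  \(S\) has no invariant cohomology in odd degree, \(\pi^*\Theta(\wt
  Y)\) spans the same \(\Q\)-vector space as
  \[
  M = \bigl(H^0(E,\Z) \oplus H^2(E,\Z)\bigr) \otimes T .
  \]
  The lattice \(\Lambda(E \times S)\) is the even integral cohomology,
  so \(M\) is primitive in it.  The maps \(\pi^*\) and \(\pi_*\)
  preserve the lattices \(\Lambda\), and \(\pi^*\pi_*\) is
  multiplication by \(|G|\) on invariant classes.  Therefore
  \[
  |G| \cdot M \subset \pi^* \Theta(\wt Y) \subset M .
  \]
  As \(\pi^*\) multiplies the pairing by \(|G|\), there are finitely
  many possibilities for \(M\), together with its Hodge structure and
  pairing.

  Now \(M \cong T \oplus T\) as a Hodge structure, up to Tate twist,
  and its pairing has discriminant \((\disc T)^2\).  The algebra \(N =
  \End(T_\Q)\) is a totally real or CM field, and the adjoint for the
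  intersection form is complex conjugation~\cite[Ch.\ 3]{k3book}.  By
  the Jordan--Zassenhaus theorem for the order \(\End(M)\), the Hodge
  structure \(M\) has finitely many direct summands up to isomorphism.
  So we may fix the Hodge structure \(T\), and one possible
  intersection form \(q_0\) on it.  Every other possible form is
  \(q_0(a\,\cdot\,,\,\cdot\,)\), where \(a\) has bounded norm and lies
  in a fixed lattice in the totally real subfield \(N_0 \subset N\).
  There are finitely many such \(a\) modulo any subgroup of finite
  index in the units of \(N_0\).  The squares of those units of
  \(N_0\) that are automorphisms of \(T\) form such a subgroup.  Thus
  there are finitely many possibilities for \(T\) up to Hodge
  isometry, and so for \(S\)~\cite[Theorem 5.1, Proposition
  5.3]{bmsurfaces}.

  The map \(\pi\) is the pullback of the isogeny \(E \to \Alb(\wt
  Y)\).  An automorphism of \(\wt Y\) normalizes \(E\), so the affine
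  map it induces on \(\Alb(\wt Y)\) lifts to \(E\), and the
  automorphism lifts to \(E \times S\).  It follows that \(Y\) is the
  quotient of \(E \times S\) by a group of order \(m|G|\).  If \(S\)
  is abelian, Lemma~\ref{conjugacy} shows that there are finitely many
  such quotients.  If \(S\) is a K3 surface, the group lies in the
  product of its projections to \(\Aut(E)\) and \(\Aut(S)\), and we
  apply Lemma~\ref{conjugacy} to each factor.
\end{proof}

\begin{lemma}
\label{hyperkahler}
If \(X\) is hyperk\"ahler, then \(\FM(X)\) consists of finitely many
birational classes.
\end{lemma}
\begin{proof}
  Put \(\dim X = 2m\).  Every partner \(Y\) is
  hyperk\"ahler~\cite[Theorem 0.4]{hnw}.  Let \(\fg(Y) \subset \End
  H(Y)\) be the Lie algebra generated by the Lefschetz
  \(\mathfrak{sl}_2\)-triples of classes in \(H^2(Y,\Q)\).  By
  Looijenga--Lunts and Verbitsky~\cite{ll},\cite{verbitskyllv}, it is
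  semisimple, is a sub-Hodge structure, and contains the grading
  operator \(h_Y\).  Under \(h_Y\) it decomposes as \(\fg_{-2} \oplus
  \fg_0 \oplus \fg_2\), where \(\fg_2 = H^2(Y,\Q)(1)\) acts by cup
  product.  Taelman proved that the isomorphism \(H(X) \cong H(Y)\)
  induced by an equivalence carries \(\fg(X)\) to
  \(\fg(Y)\)~\cite[Theorem A]{taelman}.  Choose one equivalence for
  each \(Y\), and use it to identify \(H(Y)\), \(\Lambda(Y)\), and
  \(\fg(Y)\) with the corresponding objects \(H\), \(\Lambda\), and
  \(\fg\) for \(X\).

  Let \(\mathbf G \subset \mathrm{GL}(H)\) be the connected
  \(\Q\)-group with Lie algebra \(\fg\).  Let \(\mathbf M\) be the
  identity component of the subgroup of \(\mathbf G\) preserving the
  Hodge structure.  It is reductive, since it is the identity
  component of the centralizer in \(\mathbf G\) of the Mumford--Tate
  group, which is reductive and normalizes \(\mathbf G\).  The
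  operator \(h_Y\) defines a cocharacter of \(\mathbf M\), and so a
  parabolic \(\Q\)-subgroup \(\mathbf P_Y \subset \mathbf M\).  The
  Lie algebra of its unipotent radical consists of the Hodge classes
  in \(H^2(Y,\Q)(1)\), and so is \(\NS(Y)_\Q\).  The stabilizer
  \(\Gamma\) of \(\Lambda\) in \(\mathbf M(\Q)\) is arithmetic, and
  has finitely many orbits on the parabolic
  \(\Q\)-subgroups~\cite[\S 15]{borelbook}.  It is therefore enough to
  consider a set of partners whose groups \(\mathbf P_Y\) are
  \(\Gamma\)-conjugate.

  For two such partners we obtain a Hodge isomorphism \(\psi : H(Y)
  \to H(Y')\) which preserves \(\Lambda\) and \(\fg\), and conjugates
  \(\NS(Y)_\Q\) to \(\NS(Y')_\Q\).  By the hard Lefschetz theorem, the
  filtration of \(H(Y)\) by the subspaces \(H^{\geq 2i}\) is the
  weight filtration of a general element of \(\NS(Y)_\Q\).  So
  \(\psi\) preserves this filtration.  The space \(\fg_2\) consists of
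  the elements of \(\fg\) which strictly raise the filtration, and so
  conjugation by \(\psi\) gives a Hodge isomorphism
  \[
  \theta : H^2(Y,\Q) \to H^2(Y',\Q).
  \]

  We claim that \(\theta\) is integral and preserves the top
  self-intersection.  A class \(x \in H^2(Y,\Q)\) is integral if and
  only if \(e^x \Lambda \subset \Lambda\).  Indeed, an integral class
  is the first Chern class of a topological line bundle, while if
  \(e^x\sqrt{\td Y}\) is the Mukai vector of \(\xi\), then \(x =
  c_1(\xi)\).  So \(\theta\) identifies the integral lattices.  Next,
  the Riemann--Roch theorem shows that \(\Lambda \cap H^{4m}(Y,\Q)\)
  is generated by the class of a point.  Consequently
  \[
  x^{2m} \Lambda = \Bigl( \int_Y x^{2m} \Bigr) \cdot
  \bigl( \Lambda \cap H^{4m}(Y,\Q) \bigr).
  \]
  The polynomials \(\int_Y x^{2m}\) and \(\int_{Y'} \theta(x)^{2m}\)
  thus agree up to sign.  They are equal, as both are positive on the
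  real part of a symplectic form.  Recall the Fujiki relation \(\int
  x^{2m} = c \, q(x)^m\), where the Beauville--Bogomolov form \(q\) is
  primitive, integral, and positive on that same class.  It shows that
  \(\theta\) is a Hodge isometry, and that \(Y\) and \(Y'\) have the
  same constant \(c\).

  There are finitely many deformation types with a given dimension,
  lattice, and Fujiki constant~\cite{huybrechtsfinite}.  (A fixed
  vector of positive square becomes ample, up to sign, on some
  deformation, and the Koll\'ar--Matsusaka theorem applies.)  So we
  may suppose that our partners are all deformation-equivalent to one
  of them, \(Y_0\).  For each \(Y\) choose a Hodge isometry \(\theta_Y
  : H^2(Y_0,\Z) \to H^2(Y,\Z)\) and a parallel transport operator
  \(\tau_Y\) between the same lattices.  The monodromy group of
  \(Y_0\) has finite index in the orthogonal group of
  \(H^2(Y_0,\Z)\)~\cite{verbitskytorelli},\cite[\S 7]{markman}.  If
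  \(\tau_Y^{-1}\theta_Y\) and \(\tau_{Y'}^{-1}\theta_{Y'}\) lie in the
  same right coset, then \(\theta_{Y'}\theta_Y^{-1}\) is both a Hodge
  isometry and a parallel transport operator.  By Verbitsky's Torelli
  theorem~\cite[Theorem 1.3]{markman}, \(Y\) and \(Y'\) are then
  birational.
\end{proof}

\begin{proof}[Proof of Theorem]
  Suppose that (b) holds, and let \(f : X^0 \to B\) be the fibration
  of Lemma~\ref{fibration}.  The geometric generic fiber is abstractly
  isomorphic to a very general fiber.  It is therefore a point, an
  abelian variety, or a surface with numerically trivial canonical
  class, and the canonical cover of such a surface is abelian or K3.
  By Lemma~\ref{generic}, \(Y_k \approx X_k\) for every partner \(Y\).
  By Lemma~\ref{covers}, the \(Y_k\) fall into finitely many
  isomorphism classes over \(k\).  By Lemma~\ref{generic} again, the
  partners fall into finitely many \(K\)-equivalence classes.

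  To check the examples listed in (b), let \(F\) be a general fiber of
  a \(K\)-trivial fibration.  Every multiple of \(K_X\) is numerically
  trivial on \(F\), so its sections restrict to proportional sections
  on \(F\).  Hence \(\kappa(X,\pm K_X) \leq n - \dim F\).  If \(X\)
  has maximal Albanese dimension, then so does \(F\).  The Albanese
  map of \(F\) is a fiber bundle with connected fibers, and so \(F\)
  is abelian.

  A threefold with \(K_X \not\equiv 0\) satisfies (b), and the other
  threefolds in (a) are covered by Lemma~\ref{irregular}.  Case (c)
  follows from Lemma~\ref{hyperkahler}, because birational varieties
  with trivial canonical bundle are \(K\)-equivalent.
\end{proof}

\begin{proof}[Proof of Corollary]
  Suppose that \(K_X\) is semiample and \(\kappa(X) \geq n-2\).  An
  equivalence preserves the Kodaira dimension, nefness of the
  canonical class, and its numerical dimension~\cite{kawamataequiv}.
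  So every partner has nef and abundant, hence semiample, canonical
  class.  The partners in one \(K\)-equivalence class are minimal
  models of a single Calabi--Yau fibration of relative dimension at
  most \(2\).  Such a fibration has finitely many minimal models up to
  isomorphism, by Kawamata~\cite[Theorem 4.5]{kawamatacone} for \(n =
  3\) and by Li~\cite{li} in general.  By abundance, this covers all
  threefolds with \(K_X\) nef and \(K_X \not\equiv 0\), and
  Lemma~\ref{irregular} covers the irregular ones with \(K_X \equiv
  0\).  Finally, derived-equivalent hyperk\"ahler manifolds have the
  same \(b_2\)~\cite{taelman}, and one with \(b_2 \geq 5\) has
  finitely many birational hyperk\"ahler
  models~\cite{markmanyoshioka},\cite{av},\cite{avparabolic}.
\end{proof}

\begin{remarks}
  Lemmas~\ref{fibration} and~\ref{generic} hold for every \(X\), and
  reduce the Question to varieties with torsion canonical class over
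  function fields.  If \(X\) has no \(K\)-trivial fibration with
  fibers of positive dimension, they show that all of its partners are
  \(K\)-equivalent.

  This applies to the threefold of~\cite{lesieutre}, the blow-up \(X\)
  of \(\P^3\) at \(8\) very general points.  Here \(-K_X = 2Q\), where
  \(|Q|\) is the pencil of quadrics through the points.  The base
  curve \(C\) has genus \(1\), and \(Q\vert_C\) has degree \(0\) but
  is not torsion.  A general fiber \(F\) of a \(K\)-trivial fibration
  has \(Q\vert_F \equiv 0\), so it lies in one member \(S\) of the
  pencil and misses \(C\).  If \(F\) were a curve, it would satisfy
  \(F^2 = F \cdot C = C^2 = 0\) on the rational surface \(S\).  By the
  Hodge index theorem \(F\) would be linearly equivalent to a multiple
  of \(C\), making \(Q\vert_C\) torsion.  So the partners of \(X\) are
  precisely the smooth projective threefolds obtained from it by
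  flops.

  For a Calabi--Yau threefold, the polarized Hodge structure on
  \(H^3(X,\Z)\) modulo torsion is a derived invariant
  (see~\cite{addington}), and the period map of a polarized moduli
  space has finite fibers (see~\cite{szendroi}).  Only finitely many
  partners can therefore lie in any one bounded family.  A negative
  answer to the Question in dimension \(3\) would thus produce an
  unbounded family of Calabi--Yau threefolds with fixed Hodge numbers.
\end{remarks}

\begin{lemma}
\label{conjugacy}
Let \(k\) be the function field of a complex variety, possibly \(k =
\C\).
\begin{enumerate}
\item If \(P\) is a torsor under an abelian variety over \(k\), then
  \(\Aut_k(P)\) has finitely many conjugacy classes of subgroups of
  each finite order.
\item Let \(S\) be a K3 surface over \(k\) and \(L/k\) a finite Galois
  extension such that \(\Gal(\kb/L)\) acts trivially on
  \(\NS(S_{\kb})\) and \(\Aut(S_{\kb})\).  Then the group
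  \(\Aut_k(S_L)\) of automorphisms of the \(k\)-scheme \(S_L\) has
  finitely many conjugacy classes of finite subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
  An arithmetic group has finitely many conjugacy classes of finite
  subgroups~\cite[\S 5]{borel}.  This property passes to subgroups of
  finite index, to retracts, and to extensions with finite kernel.

  For (1), let \(A = \Aut^0(P)\).  There is an exact sequence
  \[
  0 \to A(k) \to \Aut_k(P) \to \Aut_k(A),
  \]
  and the image of the last map is the stabilizer of \([P] \in
  H^1(k,A)\).  The orbit of \([P]\) lies in the finite group
  \(\End_k(A) \cdot [P]\), so this image has finite index in the
  arithmetic group \(\Aut_k(A)\).  A fixed finite group \(\Pi\)
  therefore has finitely many homomorphisms to the image, up to
  conjugacy.  The lifts of any one of them, if they exist, are
  classified up to conjugation by \(A(k)\) by the group
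  \(H^1(\Pi,A(k))\).  By the Lang--N\'eron theorem, \(A(k)\) is an
  extension of a finitely generated group by the group \(A_0(\C)\) of
  points of a complex abelian variety.  The latter is divisible, with
  finite \(|\Pi|\)-torsion.  Both groups have finite \(H^1\), and
  hence so does \(A(k)\).

  For (2), we have \(\Aut_k(S_L) = \Aut(S_{\kb}) \rtimes \Gal(L/k)\).
  This group acts on \(\NS(S_{\kb})\) by isometries preserving the nef
  cone, and the action has finite kernel.  Let \(O^+\) be the
  arithmetic group of isometries preserving the positive cone, and
  \(O' \subset O^+\) the stabilizer of the nef cone.  Then \(O^+\) is
  the semidirect product of the Weyl group and \(O'\), and by the
  Torelli theorem the image of \(\Aut(S_{\kb})\) has finite index in
  \(O'\)~\cite[Ch.\ 8, 15]{k3book}.  So \(\Aut_k(S_L)\) is an
  extension, with finite kernel, of a subgroup of finite index in a
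  retract of \(O^+\).
\end{proof}

\end{document}
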